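\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\pr}{\mathrm{pr}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{Ideal Voronoi tessellations, Poisson flats\\ and factors of i.i.d.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The ideal Poisson--Voronoi tessellation arises in non-amenable spaces when the intensity of the nuclei tends to zero, which makes it a weak limit of factors of i.i.d. We prove that it is not itself a factor of i.i.d., and that no invariant coupling brings it close to one. This holds on every symmetric space of non-compact type and on every non-amenable Cayley graph with property~A. In contrast, we construct the Poisson process of geodesic lines in hyperbolic space as a factor of i.i.d. More generally, we solve the factor problem on every homogeneous space $G/H$ with an invariant measure, where $G$ is a connected unimodular Lie group. The Poisson process on $G/H$ is a factor of i.i.d.\ if and only if $H$ is compact or has a cocompact cyclic subgroup whose generator has an adjoint eigenvalue off the unit circle. In all other cases, every factor of i.i.d.\ random measure on $G/H$ with locally finite intensity is deterministic.
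\end{abstract}

\textbf{Keywords}: factor of i.i.d.; homogeneous space; ideal Poisson--Voronoi tessellation; invariant coupling; Poisson line process.

\section{Introduction}

A random geometric structure is a factor of i.i.d.\ if it can be computed from independent noise by a measurable rule that commutes with the symmetries of the space. Factors and their weak limits are central to probability on non-amenable spaces, with applications to local algorithms, to the cost of groups and to phase transitions; see \citet{lyons17}, \citet{am22} and \citet{bmp26}.

A prominent weak limit of factors is the ideal Poisson--Voronoi tessellation \citep{bhu19,bcp22,dcelu23,fmw23}. As the intensity of a Poisson--Voronoi tessellation of hyperbolic space tends to zero, the nuclei escape to infinity, but the cells converge in law to the sets
\begin{equation}\label{eq:cells}
C_b=\{x:\ b(x)\le b'(x)\text{ for all }b'\in\Pi\},\qquad b\in\Pi .
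\end{equation}
Here $\Pi$ is a Poisson process of Busemann functions or, equivalently, of horospheres. \citet{bcp22} use this regime to bound the Cheeger constants of hyperbolic surfaces, and \citet{fmw23} use it to prove that higher rank lattices have fixed price one. The tessellation enters the latter proof as a weak factor, whereas the genuine factors of \citet{gr25} are built at small positive intensity. To our knowledge, it has remained undecided whether the ideal tessellation is itself a factor of i.i.d., even in the hyperbolic plane or on a regular tree. The same question arises for Poisson processes of lines and hyperplanes in hyperbolic space, the latter of which are known to be mixing \citep{bgr25}. In each case the objects are unbounded and have no centre at which the noise could generate them.

Known results point in both directions. Obstructions such as the correlation bound of \citet{bsv15} pass to weak limits, so they cannot exclude the ideal tessellation. Nor can the hyperfiniteness of sparse factors \citep{fra25}, since the ideal cells are amenable on exact groups \citep{jmpw25}. Some weak limits of factors, namely Gaussian wave functions, are known not to be factors \citep{hv15,lyons17}. On the other hand, \citet{brr23} show that random interlacements, which form a Poisson process of doubly infinite random walk paths, are a factor of i.i.d.\ on every transient transitive graph.

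We answer the question for all Poisson processes on homogeneous spaces of connected unimodular Lie groups. What matters is the number of distinguishable positions of a large piece of one object. If this number is subexponential in the size of the piece, the noise obeys a law of large numbers along all positions at once, and it cannot influence which positions are occupied. This happens for horospheres and for flats of dimension at least two. Otherwise the objects are bounded, or they behave like hyperbolic geodesics, and the process can be assembled from short segments by gluing. We deduce that the ideal Poisson--Voronoi tessellation of a symmetric space stays at a positive distance from all factors of i.i.d. A second counting argument gives the same conclusion for all low intensity limits on non-amenable Cayley graphs with property~A. These include the regular trees and all non-amenable hyperbolic or linear groups.

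\section{Factors and invariant couplings}\label{sec:prelim}

Let $G$ be a connected unimodular Lie group of dimension $q\ge1$, with identity $e$, Lie algebra $\mathfrak g$ and Haar measure $m$, also written $\dd g$. We fix a left-invariant Riemannian metric with distance $d$. Closed balls are denoted by $B_r(x)$, and $B_r=B_r(e)$. Unimodularity means that $|\det\Ad(g)|=1$, so that $\|\Ad(g)\|\ge1$. Differentiating along paths gives, for some constant $C_0>0$,
\begin{equation}\label{eq:Ad}
d(xh,yh)\le\|\Ad(h^{-1})\|\,d(x,y),\qquad \log\|\Ad(g)\|\le C_0\,d(e,g).
\end{equation}

The \emph{noise} $\xi$ is a Poisson process on $G\times(0,\infty)$ with intensity $\dd g\,\dd v$. The group acts on the first coordinate by left multiplication, and we call the second coordinate the height.

\begin{definition}\label{def:factor}
Let $M$ be a random element of a standard Borel $G$-space. It is a factor of i.i.d.\ if it has the law of $\phi(\xi)$ for a measurable map $\phi$ such that $\phi(g\xi)=g\phi(\xi)$ almost surely, for each $g\in G$. A coupling $(M,M')$ of two such random elements is invariant if $(gM,gM')$ has the law of $(M,M')$ for each $g\in G$.
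\end{definition}

Two invariant couplings $(M,M')$ and $(M',M'')$ can be combined into an invariant triple by making $M$ and $M''$ conditionally independent given $M'$.

\begin{remark}\label{rk:noise}
Every homogeneous Poisson process with independent marks, on $G$ or on a quotient of $G$ by a compact subgroup, is a factor of $\xi$. By partitioning the heights, $\xi$ splits into countably many independent copies. One copy supplies independent uniform marks to the points of any simple point process independent of it. Indeed, surround each point by the open ball whose radius is the minimum of $1$ and half the distance to the nearest other point, and transform the lowest height above that ball.
\end{remark}

We need an equivariant way to pair up two Poisson processes. It rests on the following basic step of the soft local time method.

\begin{proposition}[{\citealp[Proposition 4.1]{pt15}}]\label{prop:slt}
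Let $\eta$ have the law of $\xi$, let $0<m(D)<\infty$, and let $(y,v)$ be the lowest point of $\eta$ above $D$. Obtain $\eta'$ by deleting this point and lowering all other points above $D$ by $v$. Then $y$, $v$ and $\eta'$ are independent, $y$ is uniform on $D$, $m(D)v$ is standard exponential, and $\eta'$ has the law of $\eta$.
\end{proposition}

The next result adapts the matching step of \citet{brr23} from graphs to groups.

\begin{proposition}\label{prop:match}
Let $\Pi$ and $\Pi'$ be independent Poisson processes on $G$ with intensity $\lambda m$, and let $D\subset G$ be compact with $m(D)>0$. Using independent noise, one can equivariantly assign a partner $g'\in gD$ to each $g\in\Pi$ such that
\begin{itemize}
\item[(i)] given $\Pi$, the elements $g^{-1}g'$ are independent and uniform on $D$;
\item[(ii)] the symmetric difference of $\Pi'$ and the set of partners has intensity at most $\{2\lambda/m(D)\}^{1/2}$ with respect to $m$.
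\end{itemize}
\end{proposition}

\begin{proof}
Give the points of $\Pi'$ independent uniform heights in $(0,\lambda]$, and add independent noise at heights above $\lambda$. This yields a copy $\eta$ of $\xi$ that is independent of $\Pi$. Order $\Pi$ by independent uniform marks. At the turn of $g\in\Pi$, apply the operation of Proposition~\ref{prop:slt} to the set $gD$ and the current configuration. If $(y,v)$ is the deleted point, put $g'=y$ and $E_g=m(D)v$.

The outcome at $g$ depends only on $\eta$ and on the outcomes at earlier points of $gDD^{-1}$. The expected number of dependence chains with $n$ steps that start in a bounded set $V$ is at most
\[
\lambda m(V)\{\lambda m(DD^{-1})\}^n/(n+1)!.
\]
This is summable, so each point has finitely many ancestors and the procedure is well defined. Condition on $\Pi$ and its order, and apply Proposition~\ref{prop:slt} successively along any finite subset of $\Pi$ that contains the ancestors of all its points. We obtain (i), and we see that the $E_g$ are independent standard exponential variables.

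The total amount of lowering above $y$ is
\[
S(y)=m(D)^{-1}\sum_{g\in\Pi}E_g1_{\{y\in gD\}}.
\]
By Campbell's formula, it has mean $\lambda$ and variance $2\lambda/m(D)$. Choose the finite subset above so that it contains every $g$ with $gD\cap V\ne\emptyset$. The points remaining above $V$, at their lowered heights, then form a unit intensity Poisson process independent of $S|_V$. Such a point comes from $\Pi'$ exactly when its lowered height is at most $\lambda-S(y)$. Hence the points of $\Pi'$ that are not partners have intensity
\[
\E\{\lambda-S(e)\}_+=\tfrac12\E|S(e)-\lambda|\le\tfrac12\{2\lambda/m(D)\}^{1/2}.
\]
By (i) and unimodularity, the partners have intensity $\lambda$, as does $\Pi'$. The two halves of the symmetric difference therefore have equal intensities, which gives (ii).
\end{proof}

\section{Poisson processes on homogeneous spaces}

\subsection{Introduction}

Let $H$ be a closed unimodular subgroup of $G$ with Haar measure $\dd h$. The space $G/H$ carries an invariant Radon measure $\mu$, unique up to a constant, which we normalize by
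\begin{equation}\label{eq:weil}
\int_Gf\,\dd m=\int_{G/H}\bar f\,\dd\mu,\qquad \bar f(gH)=\int_Hf(gh)\,\dd h .
\end{equation}
A locally finite measure $M$ on $G/H$ is determined by its \emph{lift} $\tilde M$, the measure on $G$ defined by $\tilde M(f)=M(\bar f)$. The lift is invariant under right multiplication by $H$.

A set is $r$-separated if its distinct points are at distance greater than $r$. For finite $F\subset H$, put
\[
\Lambda(F)=\max_{h\in F}\|\Ad(h^{-1})\| .
\]
By \eqref{eq:Ad}, this bounds the sensitivity of the pattern $xF$ to its position $x$.

\begin{definition}\label{def:types}
The subgroup $H$ is slow if, for every $r>0$, there are finite $r$-separated sets $F_k\subset H$ with
\[
|F_k|\to\infty,\qquad \log\Lambda(F_k)/|F_k|\to0 .
\]
It is axial if $H=\langle a\rangle K$ for a compact set $K$ and an element $a\in H$ such that $\Ad(a)$ has an eigenvalue of modulus different from $1$.
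\end{definition}

If $\Ad(a)$ has such an eigenvalue, then its spectral radius $\rho$ exceeds $1$, and \eqref{eq:Ad} gives
\begin{equation}\label{eq:displace}
d(x,a^jx)=d(e,x^{-1}a^{|j|}x)\ge|j|\,C_0^{-1}\log\rho,\qquad x\in G,\ j\in\mathbb Z .
\end{equation}
In particular, $\langle a\rangle$ is infinite and discrete. Slow subgroups are treated in Section~\ref{sec:slow} and axial ones in Section~\ref{sec:axial}. We show in Section~\ref{sec:class} that every non-compact $H$ is of one of these two types.

\subsection{Non-existence via uniform averaging}\label{sec:slow}

The following theorem requires neither a Poisson law nor a factor map. It is a first moment analogue of the disjointness of zero entropy systems from Bernoulli shifts \citep{fur67}.

\begin{theorem}\label{thm:slow}
Let $H$ be slow, and let $M$ be a random measure on $G/H$ with intensity $u\mu$, $u<\infty$. In every invariant coupling of $M$ with the noise,
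\[
\E\{M(A)\mid\xi\}=u\mu(A)\quad\text{almost surely},\qquad A\subset G/H\text{ Borel}.
\]
In particular, if $M$ is a factor of i.i.d., then $M=u\mu$ almost surely.
\end{theorem}

\begin{proof}
Fix $s>0$ and a non-zero smooth function $f$ supported in $B_s$. Let $\varphi(\xi)$ be a centred random variable, bounded by $1$, that depends only on the noise above $B_s$. It suffices to show that
\begin{equation}\label{eq:goal}
\E\{\varphi(\xi)\tilde M(f)\}=0 .
\end{equation}
Indeed, letting $s\to\infty$ then gives $\E\{\tilde M(f)\mid\xi\}=u\,m(f)$ for all smooth compactly supported $f$. This identifies the lift of the conditional intensity of $M$.

Define the random field
\[
\psi(x)=\int_Gf(y^{-1}x)\,\varphi(y^{-1}\xi)\,\dd y,\qquad x\in G .
\]
It is centred and bounded by $\|f\|_1$, and it is Lipschitz with the deterministic constant $\ell=\int|\nabla f|\,\dd m$. The value $\psi(x)$ depends only on the noise above $B_{2s}(x)$. For a bounded Borel set $V\subset G$, the invariance of the coupling and unimodularity give
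\begin{align}
\E\int_V\psi\,\dd\tilde M
&=\int_G\E\Big\{\varphi(y^{-1}\xi)\int1_V(x)f(y^{-1}x)\,\tilde M(\dd x)\Big\}\dd y\nonumber\\
&=\int_G\E\Big\{\varphi(\xi)\int1_V(yx)f(x)\,\tilde M(\dd x)\Big\}\dd y
=m(V)\,\E\{\varphi(\xi)\tilde M(f)\}.\label{eq:transport}
\end{align}
For finite $F\subset H$, put $\psi_F(x)=|F|^{-1}\sum_{h\in F}\psi(xh)$. Apply \eqref{eq:transport} to $V=B_1h$, use the right invariance of $\tilde M$ under $H$, and average over $h\in F$. This yields
\begin{equation}\label{eq:average}
m(B_1)\,\E\{\varphi(\xi)\tilde M(f)\}=\E\int_{B_1}\psi_F\,\dd\tilde M .
\end{equation}

Now let $F$ be $4s$-separated. For fixed $x$, the variables $\psi(xh)$, $h\in F$, are independent because $d(xh,xh')=d(h,h')$. By \eqref{eq:Ad}, the function $\psi_F$ is Lipschitz with constant $\ell\Lambda(F)$. For $0<\delta<1$, the ball $B_1$ is covered by at most $C\{\Lambda(F)/\delta\}^q$ balls of radius $\delta/\Lambda(F)$, where $C$ depends only on the metric. Hoeffding's inequality at their centres gives
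\[
\pr\Big\{\sup_{B_1}|\psi_F|>(1+\ell)\delta\Big\}
\le2C\Big\{\frac{\Lambda(F)}\delta\Big\}^q\exp\Big(-\frac{\delta^2|F|}{2\|f\|_1^2}\Big).
\]
Along the sets $F_k$ of Definition~\ref{def:types}, the right-hand side tends to zero. Thus $\sup_{B_1}|\psi_{F_k}|$ is uniformly bounded and tends to zero in probability. Since $\tilde M(B_1)$ is integrable, dominated convergence in \eqref{eq:average} proves \eqref{eq:goal}.
\end{proof}

\begin{remark}\label{rk:unipotent}
Suppose that $H$ contains an element $h$ such that $d(e,h^j)\to\infty$ and $\Ad(h)$ is unipotent. For a large integer $p$, the sets $F_k=\{h^{pj}:1\le j\le k\}$ are $r$-separated, and $\Lambda(F_k)$ grows at most polynomially. Hence $H$ is slow.
\end{remark}

\subsection{Construction via gluing}\label{sec:axial}

Fix $a\in G$ such that $\Ad(a)$ has an eigenvalue of modulus different from $1$. The \emph{segment} of length $T$ starting at $g$ is the sequence $g,ga,\dots,ga^{T-1}$. We follow the doubling scheme that \citet{brr23} use for random walks. A segment cannot be bent, so the two segments of a pair have to be moved until they lie on a common line $\tilde g\langle a\rangle$. The next lemma, a quantitative form of the classical shadowing argument \citep[cf.][]{bow75}, shows that a very small move suffices for a very large set of relative positions.

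\begin{lemma}\label{lem:connect}
For all large $n$, there are a compact set $D_n\subset G$ with $m(D_n)\ge4^n$ and a measurable map $y_n:D_n\to G$ such that, for all $w\in D_n$,
\begin{align}
d\{y_n(w)a^{-j},a^{-j}\}&\le2^{-n},\qquad j>n^2,\label{eq:past}\\
d\{y_n(w)a^{j},wa^{j}\}&\le2^{-n},\qquad 0\le j\le2^n.\label{eq:future}
\end{align}
\end{lemma}

\begin{proof}
Decompose $\mathfrak g=\mathfrak u\oplus\mathfrak p$ into the $\Ad(a)$-invariant subspaces corresponding to the eigenvalues of modulus less than $1$ and at least $1$, respectively. Since $|\det\Ad(a)|=1$, we have $\mathfrak u\ne0$. For some $\theta<1$ and all $j\ge0$,
\[
\|\Ad(a^j)|_{\mathfrak u}\|\le C\theta^j,\qquad\|\Ad(a^{-j})|_{\mathfrak p}\|\le C(1+j)^q .
\]
Here and below, $C$ denotes constants that do not depend on $j$ or $n$.

Take $X_0\in\mathfrak u\setminus\{0\}$. The operator $\mathrm{ad}\,X_0$ is nilpotent, since its conjugates by $\Ad(a^j)$ tend to zero. It is non-zero, since the connected group $G$ fixes the centre of $\mathfrak g$. Hence $\Ad(\exp tX_0)$ is a non-constant polynomial in $t$, and $d(e,\exp tX_0)\to\infty$ as $|t|\to\infty$. After rescaling $X_0$, the points $\exp(iX_0)$, $i\in\mathbb Z$, are $2$-separated. Put
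\[
\varepsilon_n=2^{-(q+2)n},\qquad J_n=\lceil4^n/m(B_{\varepsilon_n})\rceil,\qquad
D_n=\bigcup_{i=1}^{J_n}\exp(iX_0)B_{\varepsilon_n}.
\]
The union is disjoint, so $m(D_n)\ge4^n$. Moreover, $\log J_n=O(n)$.

By the inverse function theorem, for large $n$ each $w\in D_n$ can be written measurably as
\[
w=\exp(iX_0)\exp(X)\exp(Y),\qquad X\in\mathfrak u,\quad Y\in\mathfrak p,\quad |X|,|Y|\le C\varepsilon_n .
\]
Set $y_n(w)=\exp(iX_0)\exp(X)$. The distance in \eqref{eq:past} equals
\[
d\{e,a^jy_n(w)a^{-j}\}\le i|\Ad(a^j)X_0|+|\Ad(a^j)X|\le CJ_n\theta^{n^2},
\]
and the distance in \eqref{eq:future} equals
\[
d\{e,a^{-j}\exp(Y)a^j\}\le|\Ad(a^{-j})Y|\le C2^{qn}\varepsilon_n=C4^{-n}.
\]
Both bounds are at most $2^{-n}$ for large $n$.
\end{proof}

Fix $u>0$ and define
\[
\lambda_n=u2^{-n},\qquad T_n=2^n-n^2-2n-3,\qquad L_n=T_n+n^2 .
\]
Then $T_{n+1}=2T_n+n^2$ and $\lambda_nT_n\to u$. Choose $n_0$ such that $T_n\ge1$ and Lemma~\ref{lem:connect} holds for all $n\ge n_0$. Algorithm~\ref{algo} produces point processes $\Pi_n$, whose points are the starting points of segments of length $T_n$. Each stage uses fresh noise, as in Remark~\ref{rk:noise}.

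\begin{algorithm}[ht]
\caption{Equivariant construction of a Poisson process of lines $g\langle a\rangle$}\label{algo}
Let $\Pi_{n_0}$ be a Poisson process on $G$ with intensity $\lambda_{n_0}m$.\\
For $n=n_0,n_0+1,\dots$:\\
\quad Split $\Pi_n$ into $\Pi$ and $\Pi'$ by independent fair coins.\\
\quad Apply Proposition~\ref{prop:match} with $D=a^{L_n}D_n$.\\
\quad Write the partner of $g\in\Pi$ as $g'=ga^{L_n}w_g$, where $w_g\in D_n$.\\
\quad Put $\tilde g=ga^{L_n}y_n(w_g)a^{-L_n}$ and $\Pi_{n+1}=\{\tilde g:g\in\Pi\}$.\\
Return the vague limit of $\Xi_n=\sum_{g\in\Pi_n}\sum_{0\le j<T_n}\delta_{ga^j}$.
\end{algorithm}

\begin{theorem}\label{thm:axial}
If $H$ is compact or axial, then the Poisson process on $G/H$ with intensity $u\mu$ is a factor of i.i.d.\ for every $u>0$.
\end{theorem}

\begin{proof}
For compact $H$, project a homogeneous Poisson process from $G$ to $G/H$. For axial $H$, the projection $G/\langle a\rangle\to G/H$ is proper and equivariant, so it maps the invariant measure to a multiple of $\mu$. We may therefore assume that $H=\langle a\rangle$, with counting measure. We show that Algorithm~\ref{algo} returns the lift of the required process.

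\emph{The intermediate laws.} Suppose that $\Pi_n$ is Poisson with intensity $\lambda_nm$. Then $\Pi$ and $\Pi'$ are independent Poisson processes with intensity $\lambda_{n+1}m$. By Proposition~\ref{prop:match}(i), the process $\Pi_{n+1}$ is obtained by multiplying the points of $\Pi$ on the right by independent, identically distributed elements. As $m$ is right invariant, $\Pi_{n+1}$ is Poisson with intensity $\lambda_{n+1}m$. By induction, this holds at every stage.

\emph{Convergence.} For $g\in\Pi$ and $0\le j<T_n$, we have $L_n-j>n^2$. Hence \eqref{eq:past} and \eqref{eq:future} give
\[
d(\tilde ga^j,ga^j)\le2^{-n},\qquad d(\tilde ga^{L_n+j},g'a^j)\le2^{-n}.
\]
We can thus pass from $\Xi_{n+1}$ to $\Xi_n$ in three steps. We delete the $n^2$ middle points of each segment, move each remaining point by at most $2^{-n}$, and replace the segments starting at the partners by those starting at $\Pi'$. Let $f\ge0$ be compactly supported with Lipschitz constant $\ell$, and let $K$ be the closed $1$-neighbourhood of its support. By Proposition~\ref{prop:match}(ii),
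\begin{align*}
\E|\Xi_{n+1}(f)-\Xi_n(f)|
&\le n^2\lambda_{n+1}\|f\|_1+2^{-n}\ell\,u\,m(K)+T_n(2\lambda_{n+1}4^{-n})^{1/2}\|f\|_1\\
&=O(2^{-n/2}).
\end{align*}
So $\Xi_n(f)$ converges almost surely. Using a countable convergence determining family of such functions, we find that $\Xi_n$ converges vaguely to a locally finite measure $\Xi$, almost surely. Every stage is equivariant, so $\Xi$ is a factor of i.i.d.

\emph{The law of the limit.} For non-negative numbers $c_j$, finitely many of which are non-zero,
\begin{equation}\label{eq:telescope}
1-\exp\Big(-\sum_jc_j\Big)=\sum_j\{1-\exp(-c_j)\}\exp\Big(-\sum_{i<j}c_i\Big).
\end{equation}
For $0\le j\le\infty$, put
\[
I_j=\int_G[1-\exp\{-f(x)\}]\exp\Big\{-\sum_{i=1}^jf(xa^{-i})\Big\}\dd x .
\]
By dominated convergence, $I_j\to I_\infty$. Apply \eqref{eq:telescope} with $c_j=f(ga^j)$, $0\le j<T_n$, and substitute $x=ga^j$ in the $j$th term. This gives
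\begin{align*}
-\log\E\exp\{-\Xi_n(f)\}
&=\lambda_n\int_G\Big[1-\exp\Big\{-\sum_{0\le j<T_n}f(ga^j)\Big\}\Big]\dd g\\
&=\lambda_n\sum_{0\le j<T_n}I_j\longrightarrow uI_\infty .
\end{align*}
On the other hand, \eqref{eq:telescope} with $j\in\mathbb Z$ and \eqref{eq:weil} give
\[
\int_{G/H}\{1-\exp(-\bar f)\}\,\dd\mu=I_\infty .
\]
Hence $\Xi$ has the Laplace functional of the lift of a Poisson process with intensity $u\mu$. Lifting is an equivariant Borel injection, so that process is a factor of i.i.d.
\end{proof}

\section{Classification of the homogeneous spaces}\label{sec:class}

To combine Theorems~\ref{thm:slow} and~\ref{thm:axial}, we need to know that no case lies between them. This is a statement about Lie groups only, and its proof is given in the supplementary material.

\begin{proposition}\label{prop:tri}
Every closed subgroup of $G$ is compact, axial or slow.
\end{proposition}

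\begin{theorem}\label{thm:class}
Let $G$ be a connected unimodular Lie group, let $H$ be a closed unimodular subgroup, and let $u>0$. The following are equivalent:
\begin{itemize}
\item[(a)] the Poisson process on $G/H$ with intensity $u\mu$ is a factor of i.i.d.;
\item[(b)] some non-deterministic random measure on $G/H$ with locally finite intensity is a factor of i.i.d.;
\item[(c)] $H$ is compact or axial.
\end{itemize}
\end{theorem}

\begin{proof}
Clearly (a) implies (b), and (c) implies (a) by Theorem~\ref{thm:axial}. If (c) fails, then $H$ is slow by Proposition~\ref{prop:tri}. The intensity of a factor is invariant, so it is a multiple of $\mu$ whenever it is locally finite. Theorem~\ref{thm:slow} then shows that (b) fails.
\end{proof}

In particular, if the Poisson process is not a factor, then neither is any other non-empty point process on $G/H$ with locally finite intensity, provided that $\dim G/H\ge1$. The answer depends on the embedding of $H$ and not only on its isomorphism type. In $\mathrm{SL}_2(\mathbb R)$, the positive diagonal matrices and the unipotent upper triangular matrices both form a copy of $\mathbb R$. The first subgroup is axial and the second is slow.

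\section{Examples}\label{sec:examples}

\subsection{Flats in hyperbolic and Euclidean space}

A $k$-flat is a complete totally geodesic submanifold of dimension $k$. In hyperbolic space $\mathbb H^d$ and in $\mathbb R^d$, the group $G$ of orientation preserving isometries acts transitively on the $k$-flats and preserves a Radon measure on them.

\begin{proposition}\label{prop:flats}
Let $d\ge2$ and $0\le k\le d-1$. The invariant Poisson process of $k$-flats in $\mathbb H^d$ is a factor of i.i.d.\ if and only if $k\le1$. In $\mathbb R^d$, it is a factor of i.i.d.\ if and only if $k=0$.
\end{proposition}

\begin{proof}
The stabilizer of a point is compact. The stabilizer of a line in $\mathbb H^d$ contains the unit translation $a$ along the line. This element generates a cocompact subgroup, and $\Ad(a)$ has the eigenvalue $\exp(1)$, so the stabilizer is axial. The stabilizer of a hyperbolic flat with $k\ge2$ contains a non-trivial unipotent isometry, and that of a Euclidean flat with $k\ge1$ contains a non-trivial translation. Both are slow by Remark~\ref{rk:unipotent}.
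\end{proof}

Thus the Poisson hyperplane process in $\mathbb H^d$ is a factor of i.i.d.\ exactly when $d=2$.

\subsection{Horospheres in symmetric spaces}\label{sec:horo}

Let $\mathcal X$ be a symmetric space of non-compact type with base point $o$, and let $G$ be the identity component of its isometry group. Let $P$ be a minimal parabolic subgroup and $U$ the kernel of its modular character. The subgroup $U$ is closed and unimodular. Following \citet[Definition 1.3]{fmw23}, we identify $G/U$ with the orbit of Busemann functions in the direction of fastest volume growth. For $\mathcal X=\mathbb H^d$, this is the space of all horospheres. The invariant measure satisfies
\begin{equation}\label{eq:horomeasure}
\mu\{b:\ b(x)\le t\}=c_0\exp(\kappa t),\qquad x\in\mathcal X,\ t\in\mathbb R,
\end{equation}
for some $c_0,\kappa>0$. Since $U$ contains the unipotent radical of $P$, it is slow by Remark~\ref{rk:unipotent}. Theorem~\ref{thm:slow} therefore gives the following.

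\begin{proposition}\label{prop:horo}
The Poisson process $\Pi$ on $G/U$ with intensity $\mu$ is not a factor of i.i.d. In every invariant coupling with the noise, $\E\{\Pi(A)\mid\xi\}=\mu(A)$ for all Borel sets $A$.
\end{proposition}

\section{Ideal Poisson--Voronoi tessellations}\label{sec:ipvt}

The ideal Poisson--Voronoi tessellation of a symmetric space is given by \eqref{eq:cells}, with $\Pi$ as in Proposition~\ref{prop:horo} \citep{fmw23}. For $\mathbb H^d$, it is the limit constructed by \citet{dcelu23}.

We treat graphs at the same time. Let $\mathcal X$ be a Cayley graph of degree $\Delta$ of a finitely generated non-amenable group $\Gamma$, and let $o$ be the identity. In Definition~\ref{def:factor}, replace $G$ by $\Gamma$ and let $\xi$ consist of independent uniform labels on the vertices. Write $B_n(Z)$ for the $n$-neighbourhood of a set $Z$, and put $v(n)=|B_n(o)|$. By non-amenability, there is $\gamma>1$ such that
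\begin{equation}\label{eq:expand}
|B_n(Z)|\ge\gamma^n|Z|,\qquad Z\subset\mathcal X\text{ finite},\ n\ge0 .
\end{equation}
For $0<\lambda<1$, let $R$ be the least integer with $\lambda v(R)\ge1$. Represent a nucleus $z$ by the function $d(\cdot,z)-R$. The Poisson--Voronoi tessellation of intensity $\lambda$ is then given by \eqref{eq:cells}, for a Poisson process with intensity
\[
\mu_\lambda=\lambda\sum_{z\in\mathcal X}\delta_{d(\cdot,z)-R}
\]
on the space of integer-valued $1$-Lipschitz functions. In this space, the sets $\{b(o)=t\}$ are compact and open. We have $\mu_\lambda\{b(o)\le t\}=\lambda v(R+t)$, where $1\le\lambda v(R)\le\Delta+1$ and $\gamma\le v(n+1)/v(n)\le\Delta+1$. Hence every sequence $\lambda\to0$ has a subsequence along which $\mu_\lambda$ converges, weakly on each set $\{b(o)\le t\}$, to an invariant measure $\mu$.

Let $\Pi$ be a Poisson process with such an intensity $\mu$. An \emph{ideal tessellation} of $\mathcal X$ is the family \eqref{eq:cells}, where ties may be kept or broken in any way that is jointly invariant with $\Pi$. This covers all subsequential limits of Poisson--Voronoi and Bernoulli--Voronoi tessellations; see \citet{dk26} for the question of convergence.

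In both settings, $F(t)=\mu\{b:\ b(x)\le t\}$ does not depend on $x$, and
\begin{equation}\label{eq:F}
0<F(t)<\infty,\qquad F(-\infty)=0,\qquad F(+\infty)=\infty .
\end{equation}
This follows from \eqref{eq:horomeasure} and from the bounds on $v$, respectively. Moreover, $\mu$-almost every $b$ is $1$-Lipschitz and satisfies
\begin{equation}\label{eq:descent}
\min_{B_n(x)}b=b(x)-n,\qquad x\in\mathcal X,\ n\in\mathbb N .
\end{equation}
This is a standard property of Busemann functions. On a graph, it holds because the functions for which a given vertex has no lower neighbour form an open set of $\mu_\lambda$-measure $\lambda$.

The graph $\mathcal X$ has \emph{property A} if, for all $r,\varepsilon>0$, there are $S<\infty$ and probability measures $p_x$ supported in $B_S(x)$ such that $\|p_x-p_y\|_1\le\varepsilon$ whenever $d(x,y)\le r$. For Cayley graphs this is equivalent to exactness of the group. It holds for hyperbolic groups and is preserved by direct products \citep[see][]{ny12}, and it holds for all linear groups \citep{ghw05}. Put
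\[
N_t=\Pi\{b:\ b(o)\le t\}.
\]
The following counterpart of Proposition~\ref{prop:horo} is proved in the supplementary material.

\begin{proposition}\label{prop:graph}
Let $\mathcal X$ be a non-amenable Cayley graph with property~A. In every invariant coupling of $\Pi$ with the noise, $\E(N_t\mid\xi)=F(t)$ almost surely, for all $t\in\mathbb Z$.
\end{proposition}

The tessellation does not display the values of the functions $b$. It remains to find an event that it does display and that is correlated with $N_t$.

\begin{theorem}\label{thm:ipvt}
Let $\mathcal V$ be the ideal Poisson--Voronoi tessellation of a symmetric space of non-compact type, or an ideal tessellation of a non-amenable Cayley graph with property~A. Let $A_L$ be the event that $B_L(o)$ lies in one cell of $\mathcal V$. There are $L\in\mathbb N$ and $c>0$ such that, in every invariant coupling of $\mathcal V$ with the noise,
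\[
\pr(A_L\,\triangle\,A')\ge c\qquad\text{for all }A'\in\sigma(\xi).
\]
In particular, $\mathcal V$ is not a factor of i.i.d.
\end{theorem}

\begin{proof}
On the event $A_L\cap\{N_t\ge2\}$, there are two distinct points $b,b'$ of $\Pi$ such that $b'(o)\le t$ and $b\le b'$ on $B_L(o)$. For fixed $b'$, \eqref{eq:descent} provides a point $y\in B_L(o)$ with $b'(y)\le t-L$. The admissible functions $b$ satisfy $b(y)\le t-L$, so they have $\mu$-measure at most $F(t-L)$. Counting pairs gives
\[
\pr(A_L)\le\pr(N_t\le1)+F(t)F(t-L).
\]
By \eqref{eq:F}, we can choose first $t$ and then $L$ so that $\pr(A_L)\le1/4$.

Next choose an integer $s$ with $\exp\{-F(s+2L)\}\ge3/4$. If $N_s=N_{s+2L}=1$, then one function is at most $s+L$ on $B_L(o)$ and all others exceed $s+L$ there. In this case $A_L$ occurs, however ties are broken. Hence
\[
\mathrm{cov}(N_s,1_{A_L})\ge F(s)\exp\{-F(s+2L)\}-F(s)\,\pr(A_L)\ge F(s)/2 .
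\]

Extend the given coupling to an invariant triple $(\Pi,\mathcal V,\xi)$ as in Section~\ref{sec:prelim}. For $A'\in\sigma(\xi)$, Proposition~\ref{prop:horo} or Proposition~\ref{prop:graph} gives $\mathrm{cov}(N_s,1_{A'})=0$. Since $N_s$ has variance $F(s)$, the Cauchy--Schwarz inequality yields
\[
F(s)/2\le\mathrm{cov}(N_s,1_{A_L}-1_{A'})\le\{F(s)\,\pr(A_L\,\triangle\,A')\}^{1/2}.
\]
The assertion holds with $c=F(s)/4$. If $\mathcal V$ were a factor of i.i.d., we could take $A'=A_L$, which is impossible.
\end{proof}

\begin{remark}
An invariant coupling of $\mathcal V$ with a factor of i.i.d.\ tessellation $\mathcal V'$ extends to the noise that generates $\mathcal V'$. The two tessellations therefore disagree, with probability at least $c$, on whether $B_L(o)$ lies in one cell. In particular, the weak convergence of Poisson--Voronoi tessellations to $\mathcal V$ cannot be realized by invariant couplings in which this probability tends to zero.
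\end{remark}

\begin{remark}
Property~A is used only to cut the sets $\{b\le t\}$ into finite pieces. It plays the same role in the work of \citet{jmpw25} on amenability of the cells. We do not know whether it can be omitted from Theorem~\ref{thm:ipvt}.
\end{remark}

\appendix
\section{Supplementary material}

\subsection{Proof of Proposition \ref{prop:tri}}

We use the theorem of \citet{bw92}. For a bounded set of square matrices, it states that
\[
\lim_{k\to\infty}\sup_Q\|Q\|^{1/k}=\limsup_{k\to\infty}\sup_Q\rho(Q)^{1/k},
\]
where $Q$ ranges over the products of $k$ matrices from the set and $\rho$ denotes the spectral radius.

\begin{proof}[Proof of Proposition \ref{prop:tri}]
Let $H$ be closed, non-compact and not axial, and fix $r>0$. We construct the sets required in Definition~\ref{def:types} in three cases.

First, suppose that $\Ad(a)$ has an eigenvalue of modulus different from $1$ for some $a\in H$. By \eqref{eq:displace}, there is an integer $p\ge1$, depending only on $a$ and $r$, such that $\{a^{pj}x:j\in\mathbb Z\}$ is $r$-separated for every $x\in G$. Since $H$ is not axial, it is not covered by finitely many sets of the form $\langle a\rangle hB_r$. For each $J$, we can therefore choose $h_1,\dots,h_J\in H$ such that any two points from different cosets $\langle a\rangle h_i$ are at distance greater than $r$. The set
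\[
F_{J,k}=\{a^{pj}h_i:\ 1\le i\le J,\ 1\le j\le k\}
\]
is $r$-separated and has $Jk$ elements, and
\[
\limsup_{k\to\infty}\frac{\log\Lambda(F_{J,k})}{Jk}\le\frac{p\log\|\Ad(a^{-1})\|}{J}.
\]
Since $J$ is arbitrary, a diagonal sequence has the required properties. In the remaining two cases, all eigenvalues of all elements of $\Ad(H)$ have modulus $1$.

Second, suppose that some finite symmetric set $\Sigma\subset H$ generates an unbounded subgroup. Choose $s$ with $\Sigma\subset B_s$, and put $h_0=e$. Given $h_0,\dots,h_{k-1}$, the set
\[
K=H\cap\bigcup_{i<k}B_r(h_i)
\]
is bounded and contains $e$, so it is not stable under right multiplication by $\Sigma$. Choose $h_k\in K\Sigma\setminus K$. The resulting sequence is $r$-separated, and each $h_k$ lies within distance $r+s$ of an earlier term. By induction, $h_k$ and its inverse are products of at most $k$ elements of the symmetric set $H\cap B_{r+s}$. The Berger--Wang theorem, applied to $\Ad(H\cap B_{r+s})$, gives $\log\Lambda(\{h_0,\dots,h_k\})=o(k)$.

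Third, suppose that every finite subset of $H$ generates a bounded subgroup. Choose a finite set $\Sigma\subset H$ for which the space of $\Ad(\Sigma)$-invariant symmetric bilinear forms on $\mathfrak g$ has minimal dimension. By minimality, all these forms are $\Ad(H)$-invariant. One of them is an inner product, obtained by averaging over the compact closure of $\langle\Sigma\rangle$. Hence $\Ad(H)$ is bounded. As $H$ is closed and non-compact, it contains arbitrarily large $r$-separated sets, and these have the required properties.
\end{proof}

\subsection{Proof of Proposition \ref{prop:graph}}

Fix a centred random variable $\varphi(\xi)$, bounded by $1$, that depends only on the labels in $B_s(o)$. Put $\psi(x)=\varphi(x^{-1}\xi)$ for $x\in\mathcal X$. A set is called \emph{$n$-thick} if it is finite, connected and a union of balls of radius $n$. The first lemma replaces the covering argument of Theorem~\ref{thm:slow}.

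\begin{lemma}\label{lem:thick}
Let $Y_n$ be the supremum of $|K|^{-1}\big|\sum_{x\in K}\psi(x)\big|$ over all $n$-thick sets $K$ containing $o$. Then $Y_n\to0$ in probability.
\end{lemma}

\begin{proof}
Write such a set as $K=B_n(Z)$ with $|Z|=k$. The set $Z$ meets $B_n(o)$, and it is connected when points at distance at most $2n+1$ are joined. Encoding $Z$ by a walk around a spanning tree shows that there are at most $v(2n+1)^{2k}\le\exp(Cnk)$ possibilities for $Z$, where $C$ depends only on $\Delta$. By \eqref{eq:expand}, $|K|\ge\gamma^nk$.

The graph can be partitioned into $\chi=v(2s)$ sets that are $2s$-separated. Within each of them, the variables $\psi(x)$ are independent. H\"older's inequality and Hoeffding's lemma give, for fixed $K$ and $\theta\in\mathbb R$,
\[
\E\exp\Big\{\theta\sum_{x\in K}\psi(x)\Big\}\le\exp(\theta^2\chi|K|/2).
\]
By Chernoff's bound and a union bound, for every $\delta>0$,
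\[
\pr(Y_n>\delta)\le2\sum_{k\ge1}\exp\Big\{k\Big(Cn-\frac{\delta^2\gamma^n}{2\chi}\Big)\Big\},
\]
which tends to zero as $n\to\infty$.
\end{proof}

The second lemma fills most of each set $\{b\le t\}$ with disjoint thick sets.

\begin{lemma}\label{lem:cut}
Let $(\Pi,\xi)$ be an invariant coupling, and let $t\in\mathbb Z$, $n\ge1$ and $\varepsilon>0$. One can mark each $b\in\Pi$ with a set $U_b\subset\{x:b(x)\le t\}$, keeping the joint law invariant, such that all components of $U_b$ are $n$-thick and
\[
\E(N_t-N')\le\varepsilon F(t),\qquad\text{where }N'=\sum_{b\in\Pi}1_{\{o\in U_b\}}.
\]
\end{lemma}

\begin{proof}
By property~A, there are probability measures $p_x$ supported in $B_S(x)$ such that $\|p_x-p_y\|_1\le\varepsilon/v(2n+1)$ whenever $d(x,y)\le2n+1$. We round them simultaneously, as in \citet{kt02}. Take a unit intensity Poisson process of triples $(z,w,\tau)\in\mathcal X\times(0,1)\times(0,\infty)$. Among the triples with $w\le p_x(z)$, choose the one with the smallest $\tau$, and give $x$ the colour $z$. Two vertices $x$ and $y$ receive different colours with probability at most $\|p_x-p_y\|_1$, and each colour class has diameter at most $2S$.

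Let $W$ be the set of vertices $z$ such that $B_{n+1}(z)$ has a single colour. Adjacent vertices of $B_n(W)$ have the same colour, so every component of $B_n(W)$ has diameter at most $2S$ in $\mathcal X$. A union bound over $B_{2n+1}(x)$ gives
\begin{equation}\label{eq:padded}
\pr\{B_n(x)\not\subset W\}\le\varepsilon,\qquad x\in\mathcal X .
\end{equation}

The law of $W$ need not be invariant. However, the measure
\[
\hat\mu_\lambda=\lambda\sum_{z\in\Gamma}\pr\big\{(d(\cdot,z)-R,\ zW)\in\cdot\,\big\}
\]
on pairs consisting of a function and a subset of $\mathcal X$ is invariant, and its first marginal is $\mu_\lambda$. The space of subsets is compact. Along a further subsequence, $\hat\mu_\lambda$ therefore converges, weakly on each set $\{b(o)\le t'\}$, to an invariant measure $\hat\mu$ with first marginal $\mu$. The diameter bound is a closed condition, so it holds $\hat\mu$-almost everywhere. By \eqref{eq:padded},
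\begin{equation}\label{eq:padlimit}
\hat\mu\{(b,W):\ b(o)\le t,\ B_n(o)\not\subset W\}\le\varepsilon F(t).
\end{equation}
Disintegrate $\hat\mu$ over $\mu$. By uniqueness of the disintegration, the kernel is equivariant almost everywhere. Use it to attach marks $W_b$ to the points of $\Pi$, conditionally independently given $(\Pi,\xi)$. The joint law remains invariant. Put
\[
U_b=B_n\big(\{z\in W_b:\ b(z)\le t-n\}\big).
\]
The components of $U_b$ are finite unions of balls of radius $n$, and $b\le t$ on $U_b$ by the Lipschitz property. If $b(o)\le t$ and $B_n(o)\subset W_b$, then $o\in U_b$ by \eqref{eq:descent}. The bound on $\E(N_t-N')$ now follows from \eqref{eq:padlimit}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:graph}]
Take the sets $U_b$ of Lemma~\ref{lem:cut}. For $x\in U_b$, let $K_b(x)$ be the component of $U_b$ that contains $x$. Define
\[
T(x,y)=\sum_{b\in\Pi:\ x\in U_b}\frac{1_{\{y\in K_b(x)\}}}{|K_b(x)|}\,\psi(x).
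\]
Both $\sum_y|T(o,y)|$ and $\sum_x|T(x,o)|$ are at most $N_t$, which is integrable. Invariance gives $\E T(o,y)=\E T(y^{-1},o)$. Summing over $y$, we obtain the mass transport identity
\[
\E\{N'\varphi(\xi)\}=\E\sum_{b\in\Pi:\ o\in U_b}\frac1{|K_b(o)|}\sum_{x\in K_b(o)}\psi(x).
\]
Each $K_b(o)$ is $n$-thick and contains $o$, and $N'\le N_t$. It follows that
\[
|\E\{N_t\varphi(\xi)\}|\le\varepsilon F(t)+\E(N_tY_n).
\]
The last term involves only the original coupling $(\Pi,\xi)$. It tends to zero as $n\to\infty$, by Lemma~\ref{lem:thick} and dominated convergence. Since $\varepsilon$ is arbitrary, $N_t$ is uncorrelated with every bounded function of finitely many labels. Hence $\E(N_t\mid\xi)=F(t)$ almost surely.
\end{proof}

\end{document}
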